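\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{problem*}{Problem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\OO{\mathcal O}\def\II{\mathcal I}\def\FF{\mathcal F}\def\HH{\mathcal H}
\def\ep{\epsilon}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Seshadri constants of general space curves]{Seshadri constants, Newton polytopes and general space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analog of Nagata's conjecture for a very general nonspecial curve of large degree $d$ and any genus $g\leq d-3$ in $\PP^3$: its Waldschmidt constant and the inverse of its Seshadri constant both equal the largest root of $t^3-3dt+4d+2g-2$. This determines the nef and pseudoeffective cones of the blow-up. In particular, the Seshadri constant of a very general rational curve of large degree is a cubic irrationality.
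\end{abstract}
\maketitle

\section*{Introduction}

The Seshadri constant of a space curve was studied by Paoletti \cite{Pao}, who used it to bound the gonality. Let $C\subset\PP^3$ be a smooth connected complex curve of degree $d$ and genus $g$. On the blow-up of $\PP^3$ along $C$, let $H$ be the hyperplane class and $E$ the exceptional divisor. The Seshadri and Waldschmidt constants of $C$ are
\[
\varepsilon(C)=\sup\{s: H-sE\text{ is nef}\},\qquad
\widehat\alpha(C)=\inf_{S\supset C}\frac{\deg S}{\mult_CS},
\]
where $S$ runs over the surfaces containing $C$. The number $1/\varepsilon(C)$ also governs the regularity of the powers of the ideal sheaf $\II_C$ \cite{CEL}. These constants can be computed for curves that lie on a surface of low degree, as in Cutkosky's irrational example on a quartic \cite{Cut}. A general curve of large degree lies on no such surface, and the only visible constraint comes from the intersection number
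\[
\Lambda(t)=(tH-E)^3=t^3-3dt+4d+2g-2 .
\]
Let $\tau=\tau(d,g)$ be the largest real root of $\Lambda$. Nagata's conjecture on points of the plane has the following counterpart.

\begin{problem*}
Does a very general space curve of large degree satisfy $\widehat\alpha(C)=1/\varepsilon(C)=\tau$?
\end{problem*}

For surfaces that merely contain a general nonspecial curve, the expected answer is the maximal rank theorem of Hirschowitz \cite{Hir} and Ballico--Ellia \cite{BE}. For high multiplicities, the closest earlier work concerns unions of lines. Guardo, Harbourne and Van Tuyl \cite[Conj.~5.5]{GHVT} conjectured that the Waldschmidt constant of $s\gg0$ very general lines is the largest root of $t^3-3st+2s$. This was extended to linear subspaces in \cite{DHST}, and the lower bound $\lfloor\sqrt{2.5s}\rfloor$ is proved for $s>10$ in \cite{DFST}. The last section of \cite{DFST} recalls a similar conjecture for $s$ lines with $k$ nodes; its polynomial is $\Lambda$ when $s=d$ and $k=d+g-1$. For points, Nagata's conjecture and its higher dimensional form have recently been proved by OpenAI \cite{OAI2,OAI3} (see also \cite{Tev}).

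We solve the Problem for nonspecial curves. For $d\geq g+3$, let $\HH_{d,g}$ be the Hilbert scheme of smooth connected curves of degree $d$ and genus $g$ with $H^1(\OO_C(1))=0$. It is irreducible of dimension $4d$.

\begin{thm}\label{main}
There is an integer $d_0$ such that for $d\geq d_0$, $0\leq g\leq d-3$ and $C$ very general in $\HH_{d,g}$:

i) a surface with multiplicity $m$ along $C$ has degree at least $\tau m$;

ii) the class $tH-E$ is ample for every $t>\tau$.\\
Hence $\widehat\alpha(C)=1/\varepsilon(C)=\tau$.
\end{thm}

\begin{cor}\label{cor}
For such a curve, the nef cone of the blow-up is spanned by $H$ and $\tau H-E$, the pseudoeffective cone is spanned by $E$ and $\tau H-E$, and $\lim_m\operatorname{reg}(\II_C^m)/m=\tau$. For $g$ fixed and $d$ large, $\varepsilon(C)$ is an algebraic number of degree $3$.
\end{cor}

To prove Theorem \ref{main}, we break $\PP^3$ into two $\PP^2$-bundles over $\PP^1$, and $C$ into lines, conics and cubics lying in their fibers. Theorem \ref{fibers} is a Nagata type result for such plane curves. It is reduced, with no loss of volume, to the case of lines and of a polarization of degree close to $4/3$ on the fibers. There, elementary transformations turn the lines into points of small multiplicity.

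Section 1 treats points, Section 2 lines in fibers, and Section 3 plane curves in fibers. Theorem \ref{main} is proved in Section 4. The last section contains the proof of Corollary \ref{cor} and comments on the hypotheses.

\section{Newton polytopes and configurations of points}

Polytopes may have real vertices. In $\RR^n$ we write $\Vol$ for $n!$ times the volume. Let $Z$ be a finite union of points or curves in $(\CC^*)^n$. For a Laurent polynomial $f\neq0$, let $\Newt f$ be its Newton polytope and $\mult_Zf$ its least multiplicity at a point of $Z$. We say that $Z$ \emph{fills} an $n$-dimensional polytope $P$ \emph{with weight $w>0$} if
\[
\mult_Zf\leq tw\quad\text{whenever $\Newt f$ lies in a translate of $tP$, $t\geq0$.}
\]
The weight is $1$ unless specified. This notion is invariant under translations of $P$ and monomial changes of coordinates.

Let $r\in\{1,2\}$. A \emph{column} over a polytope $\Pi\subset\RR^r$ is a polytope
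\[
\{(p,e)\in\Pi\times\RR:\ \alpha(p)\leq e\leq\beta(p)\},
\]
where $\alpha\leq\beta$ are real affine functions on $\Pi$. Its \emph{height function} is $\beta-\alpha$, and its \emph{heights} are the values of $\beta-\alpha$ at the vertices of $\Pi$. We put $\Delta_1=[0,1]$ and $\Delta_2=\Delta=\{0\leq x\leq y\leq1\}$.

\begin{thm}\label{points}
Let $0<w\leq h/4$. A column over $h\Delta_r$ with heights at least $7h$ and with $\Vol=kw^{r+1}$, $k\in\ZZ$, is filled with weight $w$ by $k$ very general points.
\end{thm}

This is a variant of the results of \cite{OAI2,OAI3}. We need real polytopes and a uniform threshold, so we give a proof, which occupies this section.

All our families of configurations are algebraic and irreducible, and every point of a member is a limit of points of the nearby members. We say that a family \emph{fills} $P$ if one of its members does.

\begin{lem}\label{margin}
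If a family $\FF$ fills $P$ with weight $w$, so does its very general member. If it does not, then for any $c,A>0$ there are $t>0$ with $tA\in\ZZ$ and an integer $m>tw$ such that every $Z\in\FF$ admits $f\neq0$ with
\[
\mult_Zf\geq m,\qquad \Newt f+[-c,c]^n\subset tP.
\]
\end{lem}
\begin{proof}
For a finite set $S\subset\ZZ^n$ and an integer $m_0$, the members admitting $f\neq0$ supported on $S$ with $\mult_Zf\geq m_0$ form a closed set. The members that do not fill $P$ form the union of these sets, over the countably many pairs with $S$ in a translate of $t_0P$ for some $t_0<m_0/w$. This gives the first claim. If $\FF$ does not fill $P$, one of these sets is $\FF$. For $M$ large, take $m=Mm_0$ and choose $t\in A^{-1}\ZZ$ with $M(t_0+m_0/w)/2<t<m/w$. Since $(t-Mt_0)P$ contains a large cube, $f^M$ times a suitable monomial works.
\end{proof}

The next lemma is a form of Dumnicki's cutting method \cite{Dum}. For $\ep>0$ and $\omega\in\RR^n$, we view $\ep^\omega=(\ep^{\omega_1},\dots,\ep^{\omega_n})$ as an element of the torus.

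\begin{lem}\label{cut}
Cut $P$ into $P_-=\{\omega\cdot p\leq\lambda\}$ and $P_+=\{\omega\cdot p\geq\lambda\}$, and suppose that $Z_\pm$ fills $P_\pm$ with weight $w$. Let $Z_\ep\in\FF$, for a sequence $\ep\to0$, be such that every point of $Z_-$ is a limit of points of $Z_\ep$, and every point of $Z_+$ is a limit of points of $\ep^\omega Z_\ep$. Then $\FF$ fills $P$ with weight $w$.
\end{lem}
\begin{proof}
Otherwise, take $t,m$ and $f_\ep=\sum c_px^p$ for $Z_\ep$ from Lemma \ref{margin}. The polynomial $f'_\ep=\sum c_p\ep^{t\lambda-\omega\cdot p}x^p$ has multiplicity at least $m$ along $\ep^\omega Z_\ep$. Rescale so that the largest coefficient of the pair $(f_\ep,f'_\ep)$ has modulus $1$. A subsequence converges to a nonzero pair $(f_-,f_+)$. Then $f_\pm$ is supported in $tP_\pm$ and has multiplicity at least $m$ along $Z_\pm$, a contradiction.
\end{proof}

\begin{lem}\label{proj}
Let $P$ be a simplex and $v$ a primitive lattice vector. Suppose that the longest chord of $P$ parallel to $v$ is a translate of $[0,w]v$. If a finite subset $Z$ of the subtorus $T'=\{x^v=1\}$ fills the image of $P$ in $\RR^n/\RR v$ with weight $w$, then it fills $P$ with weight $w$.
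\end{lem}
\begin{proof}
Let $\Newt f$ lie in a translate of $tP$, and write $f=(x^v-1)^jf_1$ with $f_1|_{T'}\neq0$. Then $j\leq tw$. The set $\{p:p+[0,j]v\subset tP\}$ is obtained by moving the facets of the simplex $tP$ at constant speeds as $j$ grows, and is a point for $j=tw$. It is therefore a translate of $(t-j/w)P$. Hence $\mult_Zf\leq j+\mult_Z(f_1|_{T'})\leq j+(tw-j)$.
\end{proof}

Any $k$ distinct points of $\CC^*$ fill a segment of length $kw$ with weight $w$. Thus:
\begin{equation}\label{tri}
\parbox{0.85\textwidth}{a triangle with $\Vol=kw^2$, whose longest chord parallel to $(1,0)$ has length $w$, is filled with weight $w$ by $k$ points.}
\end{equation}

Let $N_0$ be the triangle with vertices $(0,0),(2,0),(0,3)$. For a polygon $P$, put
\[
D(P)=\max_P(3x+2y)-3\min_Px-2\min_Py,\qquad P_i=\{p:p+iN_0\subset P\},
\]
and let $[0,\rho]$ be the set of $i\geq0$ with $P_i\neq\emptyset$. The number $D(P)$ is twice the mixed area of $P$ and $N_0$, so $\area P=\int_0^\rho D(P_i)\,di$. In the next lemma, a curve of genus one acquiring a node produces a real shear. This mechanism comes from OpenAI's proof of Nagata's conjecture, as presented in \cite{Tev}.

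\begin{lem}\label{tate}
Suppose that $i\mapsto D(P_i)$ is affine, and let $P'$ be any column over $[0,\rho]$ with this height function. If $k$ points fill $P'$ with weight $w$, then $k$ points fill $P$ with weight $w$. The same holds with $P'$ and $P$ replaced by ``every pyramid of height $h$ over $P'$'' and ``every pyramid of height $h$ over $P$''.
\end{lem}
\begin{proof}
Write $D(P_i)=D(P)-\gamma i$. As $P\supset P_\rho+\rho N_0$, we have $\gamma\geq6$. So, up to a translation and an integral shear, there is $\theta\in(0,1)$ with
\[
P'=\{(i,j):0\leq i\leq\rho,\ -\theta D(P_i)\leq j\leq(1-\theta)D(P_i)\}.
\]
We treat pyramids; for polygons, omit the variable $\zeta$. Suppose that a pyramid over $P\times\{0\}$ is not filled, and take $t,m$ from Lemma \ref{margin}. At height $l\in\ZZ$, the slice $\Pi^l$ of $t$ times the pyramid is a translate of $(t-l/h)P$. Put $D_{il}=D(\Pi^l_i)=(t-l/h)D(P)-\gamma i$.

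The polynomial $F=(X-1)^2-Y(Y-1)^2$ is irreducible, with Newton polygon $N_0$. Its curve is parametrized by $(s^3-s+1,s^2)$ and has a node at $s=\pm1$. Hence, if $F$ does not divide $\phi$, the orders $p,q$ of $\phi$ on the two branches satisfy
\begin{equation}\label{bez}
p+q\leq D(\Newt\phi).
\end{equation}
Let $V(\Pi)$ be the space of Laurent polynomials in $X,Y$ supported on $\Pi$. For integers $i\geq0$, choose a complement $G_{il}$ of $F\cdot V(\Pi^l_{i+1})$ in $V(\Pi^l_i)$. Newton polygons add under products, so $F$ divides no nonzero element of $G_{il}$. We have $V(\Pi^l)=\bigoplus_i(F-\ep)^iG_{il}$ for $\ep=0$, hence for small $\ep$.

Take holomorphic coordinates $(X_1,X_2)$ at the node with $F=X_1X_2$, and put
\[
\Phi(\xi,\eta,\zeta)=\big(\ep^\theta\xi,\ \ep^{1-\theta}(1+\delta\eta)/\xi,\ \zeta\big),
\]
so that $(F-\ep)\circ\Phi=\ep\delta\eta$. Let $Z$ be any set of $k$ points in $(\CC^*)^3$. For small $\ep,\delta>0$, there is a nonzero $f\in\bigoplus V(\Pi^l)\zeta^l$ with multiplicity at least $m$ on $\Phi(Z)$. Write $f\circ\Phi=\sum\eta^i\zeta^l\,\phi_{il}\circ\Phi$ with $\phi_{il}\in G_{il}$, normalize the vector $(\phi_{il})$ and let $\delta\to0$. We get $\phi_{il}\in G_{il}$, depending on $\ep$ and not all zero, such that
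\[
\Psi_\ep=\sum\eta^i\zeta^l\,\phi_{il}(\ep^\theta\xi,\ep^{1-\theta}/\xi)
\]
has multiplicity at least $m$ on $Z$.

Now let $\ep\to0$ along a sequence on which each $\phi_{il}$ either vanishes or has $\phi_{il}/\|\phi_{il}\|$ convergent. In the second case, let $p,q$ be the orders of the limit on $X_2=0$ and $X_1=0$. The coefficients of $\xi^p$ and $\xi^{-q}$ in $\phi_{il}(\ep^\theta\xi,\ep^{1-\theta}/\xi)/\|\phi_{il}\|$ have exact orders $\ep^{p\theta}$ and $\ep^{q(1-\theta)}$. By \eqref{bez},
\[
\min(p\theta,q(1-\theta))\leq\theta(1-\theta)(p+q)\leq\theta(1-\theta)D_{il}.
\]
By the Cauchy estimates, the sum of the terms in $\xi^j$ with $j>(1-\theta)D_{il}$ or $j<-\theta D_{il}$ is $o(\ep^{\theta(1-\theta)D_{il}})$, uniformly on compact sets. Divide $\Psi_\ep$ by its largest Laurent coefficient. A subsequence then converges to a nonzero Laurent polynomial with multiplicity at least $m$ on $Z$. It is supported in $t$ times the pyramid over $P'$ with apex $(0,0,h)$. As $Z$ is arbitrary, this pyramid is not filled.
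\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
Write $P\to P'$ in the situation of Lemma \ref{tate}; the areas are equal. If $P'$ is a triangle and $\rho\geq w$, we can choose its shear so that its longest chord parallel to $(1,0)$ has length $w$. Call such a triangle \emph{final}.

a) Let $P$ be a column over $[0,h]$ with heights $\ell\geq3h$ and $0$. After an integral shear, its apex projects into the opposite side. Then $P$ contains a rectangle of size $\frac h2\times\frac{3h}2$, so $\rho\geq h/4$. The $P_i$ are homothetic to $P$, and $P\to P'$ with $P'$ final.

b) Let $P$ be a column over $[0,h]$. Then
\[
P_i=\{0\leq x\leq h-2i,\ \alpha(x)+ai\leq y\leq\beta(x)-bi\},
\]
where $a,b\geq0$ depend continuously on the slopes of $\alpha,\beta$. Put $\lambda=\beta(0)-\alpha(0)-(a+b)h/2$. If $\lambda\geq0$, then $\rho=h/2$ and $P_i=(1-i/\rho)P+(i/\rho)P_\rho$. So $D(P_i)$ is affine, with $D(P_\rho)=2\lambda$. If the projections of the two vertical sides to the $y$-axis overlap in a length $L$, then $\lambda\geq L-3h/2$.

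Suppose that both heights are at least $3h$. After an integral shear, $L\geq5h/2$. Thus $P\to P'$, where $P'$ is a column over $[0,h/2]$ with heights at least $2h$ and arbitrary shear. The number $\lambda$ attached to $P'$ is positive when the overlap is maximal, and tends to $-\infty$ with the shear. Choose the shear so that it vanishes. Then $P'\to P''$, where $P''$ is a triangle over $[0,h/4]$, which we take final. With \eqref{tri}, this proves the case $r=1$.

c) Let $r=2$, with heights $\ell_0,\ell_1,\ell_2$. A plane cuts the column into columns with heights $(s,\ell_1,0)$ and $(\ell_0-s,0,\ell_2)$. Choose $s\in[3h,4h]$ so that both have $\Vol\in w^3\ZZ$. By Lemma \ref{cut}, with $Z_\ep=Z_-\cup\ep^{-\omega}Z_+$, it is enough to fill each of them. Each is a pyramid of height $h$ over a polygon as in b). By Lemma \ref{tate}, we may replace it by a pyramid of height $h$ over a final triangle. The projection of this pyramid along $(1,0,0)$ is a triangle as in a). We conclude by Lemma \ref{proj}, Lemma \ref{tate} and \eqref{tri}.
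\end{proof}

\section{Lines in fibers and elementary transformations}

Let $u$ be the last coordinate of $(\CC^*)^{r+1}$. A list $(N_i)$ of lattice polytopes in $\RR^r$, possibly of lower dimension, defines the family of configurations
\[
\bigcup_i\{u=u_i,\ F_i=0\},\qquad u_i\text{ distinct},\quad\Newt F_i=N_i.
\]
We say that the list fills a column if this family does. We regard the $N_i$ up to translation and discard those that are points. Lemma \ref{cut} gives two rules.

\smallskip
(H) \emph{Cut a column by a non-vertical hyperplane and divide the list into two sublists. If they fill the two pieces, the list fills the column.} Take $Z_\ep=Z_-\cup\ep^{-\omega}Z_+$.

(V) \emph{Cut the base $\Pi$ along $\omega\cdot p=\lambda$, and each $N_i$ along $\omega\cdot p=\lambda_i$ into nonempty lattice polytopes $N_i^-,N_i^+$. If the lists $(N_i^\pm)$ fill the corresponding pieces, then $(N_i)$ fills the column.} As in Viro's patchworking, take very general $F_i=\sum c_px^p$ and define $Z_\ep$ by the polynomials $\sum c_p\ep^{\max(0,\omega\cdot p-\lambda_i)}x^p$.
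\smallskip

For $r=1$, the \emph{cost} of $N$ is its length. For $r=2$, its cost over $\Pi$ is $6V(\Pi,N)-2\area N$, where $V$ is the mixed area. We need only the following values.
\[
\begin{array}{l|l|l}
\Pi&N&\text{cost}\\\hline
a\Delta&j\Delta&3ja-j^2\\
{[0,b]\times[0,A]}&[0,i]\times[0,j]&3(iA+jb)-2ij\\
\{b\leq y\leq b+A,\ 0\leq x\leq y\}&\{i\leq y\leq i+1,\ 0\leq x\leq y\}&3(b+(i+1)A)-2i-1\\
\{b\leq y\leq b+A,\ 0\leq x\leq y\}&[0,i]\times\{0\}&3iA
\end{array}
\]
The table shows that costs add up in all our uses of (V). A column is \emph{balanced} for a list if its $\Vol$ equals the total cost. From now on $I=[1.3,\,4/3]$.

\begin{thm}\label{thin}
There is a constant $C_1$ with the following property. Let $A\in I$ and let $P$ be a column over $A\Delta_r$, balanced for $k$ copies of $\Delta_r$, whose heights satisfy
\[
\ell_0+\dots+\ell_r-r\ell_i\geq C_1\quad\text{for all }i.
\]
Then $k$ copies of $\Delta_r$ fill $P$.
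\end{thm}

Put $w=A-1$, so that $0.3\leq w\leq A/4$. We identify $A\Delta_r$ with $\{z\in\RR_{\geq0}^{r+1}:\sum z_i=A\}$ and write $P(\alpha,\beta)=\{\alpha\cdot z\leq e\leq\beta\cdot z\}$ for $\alpha,\beta\in\RR^{r+1}$. Its heights are $\ell_i=A(\beta_i-\alpha_i)$, and $\Vol=A^r\sum\ell_i$. Our configurations consist of hyperplanes in fibers of $\PP^r\times\CC^*\to\CC^*$. We perform the classical elementary transformation along them.

\begin{lem}\label{hecke}
Let $u_1,\dots,u_k\in\CC^*$ be distinct. Let $G=(G_{ij})_{0\leq i,j\leq r}$ be a matrix of Laurent polynomials in $u$, where $G_{ij}$ has exponents in $[\alpha'_j-\alpha_i,\beta'_j-\beta_i]$. Suppose that $\det G$ has a simple zero at each $u_s$, and that $p_s=\ker G(u_s)$ lies in the torus of $\PP^r$. If the points $(p_s,u_s)$ fill the column
\[
P'=\{\alpha'\cdot z\leq e\leq\beta'\cdot z-k\}
\]
with weight $w$, then $k$ copies of $\Delta_r$ fill $P(\alpha,\beta)$.
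\end{lem}
\begin{proof}
Suppose not, and apply Lemma \ref{margin} with $c=2k$. View $f$ as a form of degree $tA$ in $Z=(Z_0,\dots,Z_r)$. By closedness, such an $f$ exists for any choice of hyperplanes in the fibers over the $u_s$. We choose the images of the $G(u_s)$. Put
\[
m_0=\lceil t\rceil\leq m,\qquad \varphi=\prod(u-u_s),\qquad f'=\varphi^{2-m_0}f(G(u)Z,u)\neq0 .
\]
Near $u_s$, after holomorphic changes of frame in the source and target, $G=\operatorname{diag}(u-u_s,1,\dots,1)$. Then $f=\sum Z_0^jf_j$, where $f_j$ is a form of degree $tA-j$ in $Z_1,\dots,Z_r$, divisible by $(u-u_s)^{m_0-j}$ if $j<m_0$. So $f'$ is a Laurent polynomial, and its multiplicity at $(p_s,u_s)$ is at least $tA-m_0+2>tw$.

By the condition on the $G_{ij}$, the exponents of $f(G(u)Z,u)$ satisfy $\alpha'\cdot z\leq e\leq\beta'\cdot z-2k$. As $\Newt\varphi=[0,k]$, we get $\Newt f'\subset tP'$, a contradiction.
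\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
\emph{Step 1: nearly parallel ends.} Call $\alpha,\beta$ \emph{adjacent} if no integer lies strictly between $\alpha_j-\alpha_i$ and $\beta_j-\beta_i$, for any $i,j$. We show that in this case $P(\alpha,\beta)$ is filled as soon as it is balanced and $k\geq k_0$, an absolute constant.

Write $k=\sum_{j=0}^r n_j$ with $|n_i-n_j|\leq1$, and take $\alpha'=\alpha$, $\beta'_j=\beta_j+n_j$. The heights of $P'$ are $\ell_j+An_j-k$, and differ from each other by at most $2A$. Balancedness gives $\Vol P'=kw^{r+1}$, because
\[
1+A(A-2)=w^2,\qquad 3A-1+A^2(A-3)=w^3 .
\]
So for $k\geq k_0$, Theorem \ref{points} applies to $P'$.

It remains to find $G$ for very general points. First let $n_j$ of the $p_s$ be the $j$-th coordinate vector, and let $\varphi_j$ be the product of the corresponding factors $u-u_s$. Then $G^0=\operatorname{diag}(\varphi_j)$ has allowed exponents and $G^0(u_s)p_s=0$. By adjacency, each $G_{ij}$ has at least $n_j$ consecutive allowed exponents. By Lagrange interpolation, the linear map $G\mapsto(G(u_s)p_s)_s$ is therefore surjective. Hence for all nearby $(p_s,u_s)$ its kernel contains a matrix close to $G^0$, whose determinant has simple zeros at the $u_s$. Choose these points very general and apply Lemma \ref{hecke}.

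\emph{Step 2: steep columns.} Let $n\geq1$. For $r=1$, the triangle with vertices $(0,0)$, $(0,n/A)$, $(A,n)$ has heights $(n/A,0)$. It is balanced for $n$ points, and filled by \eqref{tri}.

For $r=2$, take $k=n$ and
\begin{align*}
\alpha&=n\Big(0,\frac{w^2}{A^3},\frac wA\Big),&
\beta&=n\Big(0,\frac1A,\frac1A+\frac{w^2}{A^2}\Big),\\
\alpha'&=n\Big(\frac{w^2}{A^3},0,\frac wA\Big),&
\beta'&=n\Big(\frac1A+\frac{w^2}{A^2},\frac1A,1\Big),
\end{align*}
\[
G=\begin{pmatrix}0&-1&u^n\\-1&1&0\\-1&0&1\end{pmatrix}.
\]
The exponents of $G$ are allowed, $\det G=u^n-1$, and every $p_s$ is $(1:1:1)$. In the coordinates $(z_1,z_2,e)$, the simplex $P'$ has vertices
\[
(0,0,nw^2/A^2),\quad(0,0,nw^2/A),\quad(A,0,0),\quad(0,A,nw).
\]
Its longest chord in the direction $z_1$ has length $w$. Its projection has vertices $(0,0)$, $(0,nw^2/A)$, $(A,nw)$. The longest chord of this triangle in the direction $z_2$ has length $w$, and the triangle projects onto $[0,nw]$. By two applications of Lemma \ref{proj}, our points fill $P'$ with weight $w$. So $n$ copies of $\Delta$ fill $P(\alpha,\beta)$, which is balanced and has heights $\frac n{A^2}(0,2A-1,A)$.

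We may permute the indices in these steep columns, and add the same vector of $\ZZ^{r+1}+\RR\mathbf 1$ to $\alpha$ and $\beta$, where $\mathbf 1=(1,\dots,1)$.

\emph{Step 3: stacking.} Here $O(1)$ is independent of $C_1$. Let $\mathbf e_i$ be the coordinate vectors. The hypothesis says that
\[
(\ell_0,\dots,\ell_r)=C_1\mathbf 1+\sum x_i(\mathbf 1-\mathbf e_i)\quad\text{with }x_i\geq0 .
\]
So there are at most six steep columns whose heights add up to $(\ell_i)-C_1\mathbf 1+O(1)$.

Modulo $\RR\mathbf 1$, two vectors at distance $O(1)$ are joined by $O(1)$ steps between adjacent vectors: subdivide the segment where it crosses the hyperplanes $\gamma_i-\gamma_j\in\ZZ$. Thus, modulo $\RR\mathbf 1$, there is a sequence $\alpha=\gamma^0,\dots,\gamma^s=\beta$ with $s=O(1)$, in which each chosen steep column occurs once as a step, and all other steps, including the last, are adjacent pairs.

Successively add multiples of $\mathbf 1$ to $\gamma^1,\dots,\gamma^{s-1}$, so that the steep steps are the chosen columns and each other $P(\gamma^{j-1},\gamma^j)$, $j<s$, is balanced for $k_0$ copies of $\Delta_r$. The last column is then balanced for the remaining copies, and its $\Vol$ is $(r+1)A^rC_1-O(1)$. For $C_1$ large, Step 1 applies to it. We conclude by (H).
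\end{proof}

\section{Configurations of plane curves in fibers}

\begin{thm}\label{fibers}
There is $h_0$ with the following property. Let $h\geq h_0$, $h/3\leq\sigma\leq h$ and $0\leq\mu h\leq2\sigma/3$. Consider a list of copies of $\Delta$, $2\Delta$, $3\Delta$, at most half of which are $\Delta$. If a column over $h\Delta$ with height function $\sigma-\mu y$ is balanced for this list, then the list fills it.
\end{thm}

We will cut $h\Delta$ into triangles covered by Theorem \ref{thin}, and rectangles. Throughout, $h$ is large, and $X\asymp Y$ means that $X/Y$ lies between two positive absolute constants. For $A\in I$ we put $\lambda=1-\frac1{3A}$, so that $0.743\leq\lambda\leq3/4$. A column over $A\Delta$ is balanced for $k$ copies of $\Delta$ exactly when its height at the centroid is $\lambda k/A$.

\begin{lem}\label{tensor}
For $i=1,2$, let $\{\alpha_i\leq e\leq\beta_i\}$ be a column over an interval $J_i$, filled by a list $\mathcal N_i$. Then the column
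\[
\{\alpha_1(x)+\alpha_2(y)\leq e\leq\beta_1(x)+\beta_2(y)\}
\]
over $J_1\times J_2$ is filled by the segments $N\times\{0\}$, $N\in\mathcal N_1$, and $\{0\}\times N$, $N\in\mathcal N_2$.
\end{lem}
\begin{proof}
Take very general configurations $Z_1,Z_2$ for the two lists; they lie in different fibers. If the claim fails, Lemma \ref{margin} with $c=2$ gives $t,m$ and $f$ for the corresponding union of curves. On the $u$-line, put
\[
V_i=\bigoplus_{j\in tJ_i\cap\ZZ}\OO_{\PP^1}\big(\lfloor t\beta_i(j/t)\rfloor[\infty]-\lceil t\alpha_i(j/t)\rceil[0]\big).
\]
View its local sections as Laurent polynomials in the $i$-th variable. Let $V'_i\subset V_i$ be the subsheaf of those with multiplicity at least $m$ on $Z_i$. Since $Z_i$ fills its column, $H^0(V'_i)=0$. So $V'_i$ is a sum of line bundles of negative degree, and $H^0(V'_1\otimes V'_2)=0$. But the margin $c=2$ makes $f$ a section of $V_1\otimes V_2$. It lies in $V'_1\otimes V'_2$, since at each point of $\PP^1$ at most one factor has been modified. This is a contradiction.
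\end{proof}

In the next two lemmas, $P$ is a column over $[0,b]\times[0,A]$ with $A\in I$ and height function $W$. It is balanced for a list made of horizontal segments of length at most $3$, and of $k\asymp h$ polytopes $[0,i]\times[0,1]$. We write $W=X(x)+Y(y)$, where
\[
X(x)=W(x,A/2)-\frac k{2A},\qquad Y(y)=\frac k{2A}+\frac{\partial W}{\partial y}\Big(y-\frac A2\Big).
\]

\begin{lem}\label{rect}
Suppose that all $k$ polytopes have $i=0$, and that $X\asymp h$, $Y\asymp h$. Suppose also that either $b\asymp h$, or else all the horizontal segments have length $1$ and $b/j\in[1.31,1.33]$ for some integer $j$. Then the list fills $P$.
\end{lem}
\begin{proof}
A column with height function $Y$ has $\Vol=k$ and is filled by Theorem \ref{thin}. By balancedness, a column with height function $X$ has $\Vol=n$, the total length of the horizontal segments. By Lemma \ref{tensor}, it is enough to fill it.

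In both cases there is an integer $j$ with $b/j\in[1.31,1.33]$. Divide $[0,b]$ into $j$ equal parts, and move the division points by $O(1/h)$ so that each piece has integral $\Vol$. By (V) and Theorem \ref{thin}, it remains to deal out the $n$ unit segments in the required numbers, so that units of the same horizontal segment go to different pieces.

There is something to check only if $b\asymp h$. Then $n\asymp h^2$, and each piece takes $O(h)$ units. Number the units segment after segment, sort them by their residue modulo $3$, and deal them out in this order. Two units of one segment are then at least $n/3-O(1)$ places apart.
\end{proof}

\begin{lem}\label{cross}
Suppose that all $k$ polytopes have $i\in\{1,2\}$, that $b\asymp h$, $\partial W/\partial y=O(1)$, and
\[
(\lambda-\tfrac12)k/A-O(1)\leq X\leq O(h).
\]
Then the list fills $P$.
\end{lem}
\begin{proof}
We use (V) to cut $[0,b]$ into four parts, indexed by $\ZZ/4\ZZ$. The $p$-th polytope $[0,i]\times[0,1]$ leaves a unit square in part $p$, another one in part $p+1$ if $i=2$, and a vertical unit segment in the other parts. So each part receives $c$ squares, with $k/4-1\leq c\leq k/2+2$. A part is balanced exactly when its horizontal segments have total length $2\int X-(1-\frac2{3A})c$. As $X\asymp h$, we achieve this, without breaking any horizontal segment, with parts of width $b/4+O(1)$.

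Consider one part, say $[0,b']\times[0,A]$, and put $\ell=\lambda c/A$. Set aside horizontal segments of total length $n'=2(b'-A)(\ell-\frac c{2A})+O(1)$. There are enough of them, because
\begin{equation}\label{half}
\ell-\frac c{2A}=(\lambda-\tfrac12)\frac cA\leq\frac X2+O(1).
\end{equation}
Divide the part into the two halves of $[0,A]^2$ cut by $x=y$, and the rectangle $R=[A,b']\times[0,A]$. Let $W'=\ell+\kappa(x+y-A)$, where $\kappa=O(h^{-2})$ is chosen so that $W'$ equals $\frac c{2A}+\frac{n'}{2(b'-A)}$ at the centroid of $R$. By (H), we cut the column into two, with height functions $W'$ and $W-W'$.

The first receives the $c$ squares and the segments set aside. By (V), it splits into two triangular columns, each balanced for $c$ unit triangles, and a column over $R$ balanced for $c$ vertical segments and the segments set aside. Theorem \ref{thin} and Lemma \ref{rect} apply to them. The second column is balanced for the rest of the list, and Lemma \ref{rect} applies to it by \eqref{half}.
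\end{proof}

\begin{proof}[Proof of Theorem \ref{fibers}]
\emph{Step 1: cutting into slabs.} The triangle $j\Delta$ is the union of its \emph{bands} $\{i\leq y\leq i+1\}$, of orders $i=0,\dots,j-1$. Let $n_0$ be the number of triangles in the list and $n_1$ the number of bands. Then $n_1\asymp h^2$ and $n_1/3\leq n_0\leq2n_1/3$. Order the triangles by decreasing size. Number their bands of order $0$, then those of order $1$, then those of order $2$. Two bands of one triangle are at least $n_0/2$ places apart.

Let $s(n)$ be the sum of $2i+1$ over the first $n$ bands, extended piecewise linearly to real $n$. We define a continuous function $n(a)$ on $[1.3,h]$ by
\begin{equation}\label{na}
3a\,n(a)-s(n(a))=3\sigma a^2-2\mu a^3.
\end{equation}
The right-hand side is $\Vol$ of the part $y\leq a$ of the column. Explicitly, $n(a)=(3\sigma a^2-2\mu a^3)/(3a-1)$ until this reaches $n_0$, at a point $a^*$. Both $a^*$ and $h-a^*$ are $\asymp h$. For $a\geq a^*$, equation \eqref{na} has a unique solution, and $n(h)=n_1$. Differentiating in the two ranges gives
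\begin{equation}\label{der}
n'(a)=\sigma\Big(1-\frac1{(3a-1)^2}\Big)-\frac43\mu a+O(1)\asymp h .
\end{equation}

Divide each of $[0,a^*]$ and $[a^*,h]$ into equal intervals of length $1.32+o(1)$. Move the interior division points by $O(1/h)$ so that $n$ takes integral values there. At each division point $a$, cut the column along $y=a$, and cut each triangle so that its bands among the first $n(a)$ are on the lower side. By \eqref{na}, all the resulting slabs are balanced, and by (V) it is enough to fill them. Theorem \ref{thin} fills the first one.

Consider another slab $b\leq y\leq b+A$. Its list consists of $k=n(b+A)-n(b)\asymp h$ bands, which come from different triangles, and of horizontal segments of length at most $3$. If $b<a^*$, the bands have order $0$, the segments have length $1$, and $b/j\in[1.31,1.33]$ for an integer $j$. If $b\geq a^*$, the bands have order $1$ or $2$. By \eqref{der},
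\begin{equation}\label{kA}
\frac kA=\sigma\Big(1-\frac1{(3b-1)(3b+3A-1)}\Big)-\frac43\mu b+O(1).
\end{equation}

\emph{Step 2: cutting a slab into four cells.} Divide the list into two sublists, sharing the copies of each polytope as equally as possible. By (H), we cut the slab into a lower column with height function $W$, to be chosen, and an upper one. By (V), we cut the lower column along $x=b$ into a rectangular cell and a triangular cell. A band of order $i$ gives $[0,i]\times[0,1]$ and $\Delta$, and the horizontal segments go to the rectangle. We do the same with the upper column after the reflection $x\mapsto y-x$, which preserves the base and the polytopes of the list.

There is a unique $W$ for which the two lower cells and the upper triangular cell are balanced. Indeed, this prescribes $W$ at the three non-collinear centroids
\[
(b/2,\ b+A/2),\qquad(b+A/3,\ b+2A/3),\qquad(A/3,\ b+2A/3).
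\]
The fourth cell is then balanced too. If the list were shared exactly in half, the solution would be, by symmetry,
\[
W_0=\tfrac12(\sigma-\mu y)-\theta\,(x-y/2),
\]
with $\theta$ chosen so that $W_0$ equals $\ell=\frac{\lambda k}{2A}$ at the second centroid. Thus
\[
\theta b=\sigma-\mu b-2\ell+O(1).
\]
Rounding changes the three prescribed values by $O(1)$. So $W-W_0$ and its gradient are $O(1)$ on the base. After the reflection, the upper height function is also $W_0+O(1)$, and the following estimates apply to both columns.

\emph{Step 3: estimates.} By \eqref{kA} and $\lambda\leq3/4$, we have $\sigma/4-O(1)\leq\theta b\leq\sigma+O(1)$. In particular $\theta>0$. We claim that
\begin{equation}\label{key}
\ell-\theta A\asymp h .
\end{equation}
For $b\geq\sqrt h$, this holds because $\theta=o(h)$. For $b\leq\sqrt h$, equation \eqref{kA} and $b,A\geq1.3$ give $2\ell\geq0.743\cdot0.949\,\sigma-o(h)$. So $\ell\geq0.35\,\sigma$, $\theta b\leq0.3\,\sigma$ and $\theta A\leq0.31\,\sigma$, which proves \eqref{key}.

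Up to $O(1)$, the triangular cell has heights $\ell$ and $\ell\pm\theta A/2$. By \eqref{key}, Theorem \ref{thin} applies to it. The rectangular cell has $k'=k/2+O(1)$ polytopes $[0,i]\times[0,1]$. Since $\theta>0$ and $W_0(b,b+A/2)=\ell+\theta A/4+O(1)$, its functions $X,Y$ satisfy
\[
X\geq(\lambda-\tfrac12)\frac{k'}A-O(1),\qquad
Y\geq\frac{k}{4A}-\frac{\theta A}4-O(1)\geq\frac{\ell-\theta A}4-O(1).
\]
Both are also $O(h)$. These estimates show in particular that the two height functions are positive, so the cut of Step 2 is legitimate. If $b<a^*$, Lemma \ref{rect} applies. If $b\geq a^*$, then $\theta=O(1)$ and Lemma \ref{cross} applies.
\end{proof}

\section{The Seshadri constant of a nonspecial curve}

\subsection{A union of lines}
Start with a path with vertices $0,1,\dots,d-g$, and put $x_0=1$, $y_0=2$. Add the first $g$ edges of the ladder
\[
x_0x_1,\ y_0y_1,\ x_1y_1,\ x_1x_2,\ y_1y_2,\ x_2y_2,\ \dots
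\]
Label the vertex $i$ of the path by $i\in\ZZ/6\ZZ$. Label the pairs $(x_j,y_j)$, $j\geq0$, periodically by
\[
(1,2),\ (4,5),\ (3,0),\ (2,1),\ (5,4),\ (0,3).
\]
We get a connected graph with $d$ edges and valences $\delta_i\leq3$, such that:

i) each edge joins an even vertex to an odd vertex, parity being that of the label;

ii) the neighbors of any vertex have distinct labels;

iii) at most four vertices have valence $1$, and the valences of the vertices with a given label add up to $d/3+O(1)$.

Choose a general plane for each vertex, and for each edge take the line where the two planes meet. The union $C^\circ$ of these lines is a nodal curve. It is obtained from a chain of lines by adding $g$ lines, each meeting two earlier ones. So it has arithmetic genus $g$ and $H^1(\OO_{C^\circ}(1))=0$. A connected nodal curve with this vanishing is smoothable \cite{HH}, so $C^\circ$ lies in the closure of $\HH_{d,g}$. It has $\sum\binom{\delta_i}2=d+g-1$ nodes, whence
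\begin{equation}\label{sq}
\sum\delta_i^2=4d+2g-2 .
\end{equation}

\subsection{Degeneration to plane curves}
Let $\mathcal X$ be the blow-up of $\PP^3\times\mathbb A^1$ along $\{X_2=X_3=\ep=0\}$, where $\ep$ is the coordinate of $\mathbb A^1$. Put
\[
v=X_1/X_0,\qquad u=X_3/X_2,\qquad z=X_2/X_0,\qquad z'=\ep/z.
\]
The fiber over $0$ is $Y_-\cup Y_+$. Both components are isomorphic to the blow-up of $\PP^3$ along a line. They are $\PP^2$-bundles, $Y_-$ over the $u$-line and $Y_+$ over the $v$-line, and they meet along the quadric $Q=\{z=z'=0\}$.

Let $\mathcal S$ be the space of the following curves in $Y_-\cup Y_+$. Choose distinct $u_i\in\CC$ for the even vertices and distinct $v_j\in\CC$ for the odd ones. For $i$ even, take in the fiber $u=u_i$ of $Y_-$ a plane curve
\[
\Gamma_i:\quad\prod_{j\text{ adjacent to }i}(v-v_j)+z\,G_i(v,z)=0,\qquad\deg G_i<\delta_i .
\]
For $j$ odd, take $\Gamma_j\subset Y_+$ in the same way, exchanging $u,v$ and replacing $z$ by $z'$. Let $s_{ij}$ be the slope $dv/dz$ of $\Gamma_i$ at the point $(u_i,v_j)\in Q$. For fixed $i$, the $s_{ij}$ are independent linear functions of $G_i$. Let $\mathcal S'\subset\mathcal S$ be defined by the condition
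\begin{equation}\label{R}
\text{for $j$ odd, $s_{ij}=p_j(u_i)$ for some polynomial $p_j$ of degree at most $1$,}
\end{equation}
and the symmetric condition for the even vertices. This is one linear equation for each vertex of valence $3$; it is analogous to Speyer's well-spacedness condition \cite{Spe}. The equations involve disjoint sets of slopes. So $\mathcal S'$ is irreducible, and vertices of valence $1,2,3$ contribute $2,4,7-1$ to its dimension. Hence $\dim\mathcal S'=2\sum\delta_i=4d$.

\begin{prop}\label{lift}
Every curve of $\mathcal S'$ is a limit in $\mathcal X$ of curves $C_\ep\in\HH_{d,g}$, with $\ep>0$ tending to $0$.
\end{prop}
\begin{proof}
Let $\HH$ be the closure of $\HH_{d,g}\times\CC^*$ in the Hilbert scheme of complete curves in $\mathcal X$. Its fiber $\HH_0$ has pure dimension $4d$, and $\ep$ is an open map on $\HH$. So it is enough to show that $\mathcal S'\subset\HH_0$.

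Build $C^\circ$ from the planes $u-u_i=z'q_i(v)$ and $v-v_j=z\,p_j(u)$, with general polynomials $q_i,p_j$ of degree $1$. As $\ep\to0$, each line breaks into two lines meeting on $Q$. The union of the limits is a nodal curve $C_0^\circ\in\mathcal S'$ of arithmetic genus $g$. It is therefore the flat limit, and $C_0^\circ\in\HH_0$. A curve of $Y_-\cup Y_+$ close to $C^\circ_0$ is transverse to $Q$, and $u$ (resp.\ $v$) is constant on the connected components of its part in $Y_-$ (resp.\ $Y_+$). So it belongs to $\mathcal S$. By the dimension count, it now suffices to prove that $\HH_0\cap\mathcal S\subset\mathcal S'$.

Let $C_0\in\mathcal S$, and consider a first order deformation of $C_0$ in $\mathcal X$, over $\CC[\eta]/(\eta^2)$. On it, $\ep=c\eta$ for a constant $c$. Near $(u_i,v_j)\in Q$ it has equations
\[
zz'=c\eta,\qquad u=u_i+z'a(z')+\eta\phi,\qquad v=v_j+z\,b(z)+\eta\psi,
\]
with $b(0)=s_{ij}$. Along $\Gamma_j\setminus Q$ we thus have $v=v_j+\eta\chi$, where the function $\chi$ has polar part $cs_{ij}/z'$ at each point of $\Gamma_j\cap Q$. Then $z'\chi$ is a section of $\OO_{\Gamma_j}(1)$, hence the restriction of a linear form. If $c\neq0$, this gives \eqref{R}, and by symmetry $C_0\in\mathcal S'$.

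If $c=0$, then $\chi$ is constant, and likewise on $Y_-$. So each plane curve deforms inside a moving fiber, and the deformation is tangent to $\mathcal S$. Consequently, at a point of $\mathcal S\setminus\mathcal S'$ the Hilbert scheme is smooth and coincides with $\mathcal S$. Such a point is not in $\HH$.
\end{proof}

\subsection{Proof of Theorem \ref{main} i)}
Use the torus coordinates $(v,1/z,u)$, with exponents $(x,y,e)$. A form of degree $n$, divided by $X_2^n$, has its Newton polytope in $\frac n\tau P$, where
\[
P=\{0\leq x\leq y,\ 0\leq e\leq\tau-y\}.
\]
So we must show that $\HH_{d,g}$ fills $P$. Note that $\tau^2=3d+O(\sqrt d)$, uniformly in $g$.

The function $3\tau h^2-2h^3-\sum_{i\text{ even}}(3\delta_ih-\delta_i^2)$ is $O(\tau^2)$ at $h=\tau/2$, and its derivative nearby is $\tau^2/2+O(\tau)$. Let $h=\tau/2+O(1)$ be a zero, and cut $P$ along $y=h$. Then $P_-$ is a column over $h\Delta$, balanced for the list $(\delta_i\Delta)_{i\text{ even}}$. Exchanging $(X_0,X_1)$ and $(X_2,X_3)$ turns $P_+$ into a column of the same form over $(\tau-h)\Delta$. It is balanced for $(\delta_j\Delta)_{j\text{ odd}}$, because by \eqref{sq}
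\[
\Vol P=\tau^3=3d\tau-\sum\delta_i^2 .
\]

We claim that the family $\FF$ of the curves $\bigcup_{i\text{ even}}\Gamma_i$ satisfying \eqref{R} fills $P_-$. The same then holds for the odd vertices and $P_+$. So the two halves of a very general curve of $\mathcal S'$ fill $P_-$ and $P_+$. Proposition \ref{lift} and Lemma \ref{cut}, with $\omega=(0,1,0)$, then finish the proof.

To prove the claim, cut $P_-$ into three columns $P^0,P^2,P^4$, from bottom to top, with height functions $\sigma_0$, $\sigma_2-y/2$, $\sigma_4-y/2$. Choose $\sigma_l$ so that $P^l$ is balanced for the triangles $\delta_i\Delta$ with $i$ of label $l$. By property iii),
\[
\sigma_0=\tfrac49h+O(1),\qquad\sigma_2,\ \sigma_4=\tfrac79h+O(1).
\]
So Theorem \ref{fibers} applies to the three columns.

Choose very general numbers $u_i,v_j,a_j,b_j$. Choose the $G_i$ very general subject to $s_{ij}=a_j$ if $i$ has label $0$ or $2$, and $s_{ij}=b_ju_i$ if $i$ has label $4$. Let $Z^l$ be the union of the $\Gamma_i$ of label $l$. By property ii), each $Z^l$ is a very general configuration for its list, so it fills $P^l$.

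Rescaling $u$ on $Z^2$ preserves the condition that $s_{ij}$ depends only on $j$. By Lemma \ref{cut} with $\omega=(0,0,1)$, the family defined by this condition fills $P^0\cup P^2$. Hence so does its very general member $Z^0\cup Z^2$.

Finally, the wall under $P^4$ has normal $\omega=(0,\frac12,1)$. In $\ep^{-\omega}Z^4$, the curve of index $i$ lies over $u_i/\ep$ and has slopes $\ep^{1/2}b_j\cdot(u_i/\ep)$. After changing the $G_i$ by $O(\ep^{1/2})$, the configuration $Z^0\cup Z^2\cup\ep^{-\omega}Z^4$ therefore satisfies \eqref{R}, with $p_j(u)=a_j+\ep^{1/2}b_ju$. Lemma \ref{cut} proves the claim.\qed

\subsection{Proof of Theorem \ref{main} ii)}
We use the following two results. For a divisor $L$ on a threefold, $\widehat h^i(L)=\limsup 6h^i(mL)/m^3$; these functions extend continuously to real classes.

\begin{thm}[Larson \cite{Lar}]\label{larson}
A general plane section of a general Brill--Noether curve of degree $d$ and genus $g$ in $\PP^3$ is a general set of $d$ points, unless $(d,g)=(6,4)$.
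\end{thm}

\begin{thm}[de Fernex, K\"uronya, Lazarsfeld \cite{dFKL}]\label{dfkl}
A line bundle $L$ on a complex projective variety is ample if there is a very ample divisor $B$ such that $\widehat h^i(L-sB)=0$ for all $i>0$ and all small $s\geq0$.
\end{thm}

For $m\geq0$, we have $H^i(nH-mE)=H^i(\PP^3,\II_C^m(n))$. Each line of $C^\circ$ meets at most four others, so the conormal bundle of $C^\circ$ splits on it with degrees at least $-5$. Ampleness is open, so $N_C^*(6)$ is ample for general $C$. Hence $H^1(S^jN_C^*(n))=0$ for $j<m$ and $n\geq6m$. It follows that $H^2$ and $H^3$ of $\II_C^m(n)$ vanish for $n\geq6m$.

By Theorem \ref{larson}, the very general curve $C$ has a plane section $Z$ made of $d$ very general points. Specializing them to a subset of a square grid shows that $\lceil\sqrt d\,\rceil H-E$ is nef on the blown-up plane. Since $\tau>\lceil\sqrt d\,\rceil$, Kawamata--Viehweg vanishing gives, for $m$ large and $n\geq\tau m$,
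\[
h^0(\II_C^m(n))-h^0(\II_C^m(n-1))\leq h^0(\PP^2,\II_Z^m(n))=\binom{n+2}2-d\binom{m+1}2 .
\]
By i), $h^0(\II_C^m(n))=0$ for $n<\tau m$. Summing over $n$, we get for $t>\tau$
\[
\widehat h^0(tH-E)\leq\int_\tau^t3(s^2-d)\,ds=\Lambda(t).
\]
By Riemann--Roch, $\widehat h^0(tH-E)-\widehat h^1(tH-E)=\Lambda(t)$. So $\widehat h^i(tH-E)=0$ for all $i>0$ and $t>\tau$. Theorem \ref{dfkl}, with $B=t_0H-E$ for large $t_0$, shows that $tH-E$ is ample for rational $t>\tau$, hence for all $t>\tau$. Together with i), this gives $\tau\leq\widehat\alpha(C)\leq1/\varepsilon(C)\leq\tau$.\qed

\section{Remarks on the constant $\tau$}

\subsection{Proof of Corollary \ref{cor}}
The blow-up has Picard number $2$, and $\tau H-E$ is nef and not big. This gives the two cones. By \cite{CEL}, $\operatorname{reg}(\II_C^m)/m$ tends to the nef threshold $1/\varepsilon(C)$. Finally, a rational root $t$ of $\Lambda$ is an integer with $d(3t-4)=t^3+2g-2$. Then $3t-4$ divides $54g+10$, which bounds $t$ and $d$ in terms of $g$. So $\Lambda$ is irreducible for $g$ fixed and $d$ large.\qed

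\subsection{The range of degrees and genera}
Some lower bound on $d$ is necessary. A rational quartic lies on a quadric and has trisecant lines, so $\widehat\alpha\leq2$ and $1/\varepsilon\geq3$, whereas $\tau(4,0)\simeq2.55$. We have not computed a value of $d_0$.

Theorem \ref{main} does not cover the Brill--Noether curves with $g>d-3$. In our degeneration, a connected graph with valences at most $3$ gives $g\leq d+1$. Larger genera would require plane curves of degree at least $4$ in the fibers, and the dimension count in Proposition \ref{lift} does not extend to them.

\end{document}
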